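\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
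\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fv}{\mathfrak v}

\title[Instability of gravity waves with non-constant vorticity]{Spectral instability of periodic gravity waves of arbitrary amplitude with non-constant vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study periodic gravity waves of finite depth on a curved shear current, under two-dimensional perturbations. If the vorticity function is real analytic, non-constant and negative (clockwise, for waves moving to the right), we prove that every non-flat wave without stagnation is spectrally unstable. There is no restriction on amplitude, depth or wavelength, and no genericity assumption. Every Floquet exponent carries infinitely many unstable eigenvalues, so the wave is unstable even to perturbations of its own period. For vorticity of either sign we give an instability criterion. It covers small waves with positive vorticity, apart from one explicit relation between the parameters. The instability comes from an exponentially weak resonance between short surface modes and critical layers. We bound this resonance from below by potential theory.
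\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns periodic gravity waves that travel over a flat bed on a sheared current. In a frame moving to the right with the wave, the velocity $u$, the pressure $P$ and the free surface $y=\eta(t,x)$ obey
\begin{equation}\label{euler}
\begin{cases}
\p_tu+u\cdot\nabla u+\nabla P+ge_y=0,\quad \operatorname{div}u=0&\text{in }-h<y<\eta,\\
\p_t\eta+u_1\p_x\eta=u_2,\quad P=0&\text{on }y=\eta,\\
u_2=0&\text{on }y=-h.
\end{cases}
\end{equation}
By a \emph{wave} we mean a smooth steady solution, $L$-periodic in $x$, with fluid domain $\Omega$, surface $\Sigma$ and velocity $U=(\Psi_y,-\Psi_x)$, such that
\[
\Delta\Psi=-\gamma(\Psi)\ \text{in }\Omega,\qquad \Psi|_\Sigma=0,\qquad \Psi|_{y=-h}=m,\qquad \Psi_y<0\ \text{in }\overline\Omega .
\]
The last condition excludes stagnation. The vorticity function $\gamma$ is always assumed real analytic on $[0,m]$, and we put $\gamma_0=\gamma(0)$. Then $\eta$ is real analytic \cite{CE}, and by elliptic regularity so is $\Psi$, up to the boundary. Global continua of such waves were constructed by Constantin and Strauss \cite{CS04}.

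We write
\[
W=U_1+iU_2=-qe^{i\Theta},\quad q>0,\ |\Theta|<\tfrac\pi2,\qquad \cD=U\cdot\nabla,\qquad \dot f=\cD f .
\]
The Taylor coefficient $a$ is defined by $\nabla P=a\nabla\Psi$ on $\Sigma$. We denote by $T(\Psi)$ the time a particle needs to cross one period along a streamline.

Let $e^{\lambda t}\psi$ be the perturbation of the stream function and $e^{\lambda t}\mu/|U_1|$ that of the surface. The linearization of \eqref{euler} is
\begin{equation}\label{lin}
\begin{cases}
(\lambda+\cD)\Delta\psi+\gamma'(\Psi)\cD\psi=0&\text{in }\Omega,\\
(\lambda+\cD)\mu=\cD\psi&\text{on }\Sigma,\\
(\lambda+\cD)(\nabla\Psi\cdot\nabla\psi)+\cD(\gamma_0\psi+a\mu)=0&\text{on }\Sigma,\\
\psi=0&\text{on }y=-h.
\end{cases}
\end{equation}
The first two lines are the vorticity equation and the kinematic condition. The third is the scalar product of $U$ with the linearized momentum equation, since the pressure perturbation equals $a\mu$ on $\Sigma$. We call $\lambda$ an \emph{eigenvalue with Floquet exponent} $\xi\in\R$ if \eqref{lin} has a nonzero smooth solution that is multiplied by $e^{2\pi i\xi}$ under $x\mapsto x+L$.

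\subsection{Main results}
We say that a wave is \emph{fully unstable} if there is $C>0$ with the following property: for every $\xi\in\R$ and every $\omega_0\ge C$, there is an eigenvalue $\lambda$ with Floquet exponent $\xi$ such that
\[
\omega_0\le|\Im\lambda|\le C\omega_0,\qquad \Re\lambda\ge e^{-C\sqrt{\omega_0}} .
\]
Such a wave has infinitely many unstable eigenvalues at each Floquet exponent, including $\xi=0$.

\begin{theorem}\label{thm-main}
Let $\gamma$ be non-constant, with $\gamma\le0$ on $[0,m]$ and $\gamma(m)<0$. Then every non-flat wave is fully unstable.
\end{theorem}

This is the favorable sign of vorticity, for which the current in the direction of propagation increases towards the surface. The wave need not be symmetric, have one crest per period, or lie on a bifurcation branch.

To treat other signs, parametrize $\Sigma$ by the multiple $w$ of $\int\sqrt a\,dt$, taken along a particle path, that increases by $2\pi$ over one period.

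\begin{theorem}\label{thm-gen}
Let $\gamma$ be non-constant. Consider a non-flat wave with $a>0$ on $\Sigma$ and $T'\ne0$ on $[0,m]$, and let $\sigma$ be the sign of $T'$. The wave is fully unstable in each of the following cases.
\begin{itemize}
\item[(i)] $\sigma\gamma'(\Psi)<0$ for small $\Psi>0$.
\item[(ii)] $\gamma_0-2\dot\Theta$ has no zero on $\Sigma$ and, for some integer $n\ge1$,
\[
\int_0^{2\pi}\frac{i\gamma_0-2\dot W/W}{q^2\sqrt a}\,e^{-i\sigma nw}\,dw\ne0 .
\]
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor-small}
Let $\gamma>0$ be non-constant. Consider waves of period $2\pi/k_0$ with $\eta=\mathrm{const}+\varepsilon\cos(k_0x)+o(\varepsilon)$ in $C^2$, whose stream functions converge in $C^2$ to that of a laminar flow without stagnation. Let $q_0$ be the surface speed of this flow, and put $\fg=g/(k_0q_0^2)$ and $\fv=\gamma_0/(k_0q_0)$. If
\begin{equation}\label{nonexc}
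\fv(1+3\fg^2)\ne4\fg(1-\fg),
\end{equation}
then these waves are fully unstable for all small $\varepsilon\ne0$.
\end{corollary}

\begin{rmk}
For constant vorticity, Fan and Sun \cite{FS} found two regimes in which shear suppresses the modulational instability of small waves. One is strong negative vorticity. The other is $\fv\ge2\fg$, and it works at every depth. In the second regime \eqref{nonexc} holds. For $\fg>\frac13$ this follows from $\fv\ge2\fg$, and for $\fg\le\frac13$ from the inequality $\fv+\fg>1$ given by the dispersion relation. Thus in both regimes, as long as there is no stagnation, an arbitrarily small analytic curvature of the current makes small waves unstable at every Floquet exponent.
\end{rmk}

\begin{rmk}
The results concern linear instability only. They do not cover constant vorticity or flows with stagnation. Outside the setting of Theorem \ref{thm-main}, the hypotheses of Theorem \ref{thm-gen} have to be checked, and we do not know whether they can be removed.
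\end{rmk}

\subsection{Background on the instability of periodic water waves}
The instability discovered by Benjamin and Feir \cite{BF} was proved for small irrotational waves by Bridges and Mielke \cite{BM} and by Nguyen and Strauss \cite{NS}. The unstable spectrum is described in \cite{BMV,BCMV}. For constant vorticity, the modulational criterion predicted in \cite{TKM} was established in finite depth by Fan and Sun \cite{FS}. Hsiao, Hur and Yang \cite{HHY1,HHY2} also treated the first instability away from the origin. All these results are for small amplitude.

At arbitrary amplitude, Rodrigues, Sun and Yang \cite{RSY} proved that generic irrotational Stokes waves of finite depth are unstable, with infinitely many bubbles of unstable spectrum. Like them, we use high frequency in place of small amplitude. Their bubbles come from collisions of two surface modes and occupy narrow windows of Floquet exponents. Cadiot and Haziot \cite{CH} gave a computer-assisted proof of instability along one global curve of waves with constant vorticity.

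Much less is known when the vorticity is not constant, and the transport of vorticity then creates continuous spectrum. Constantin and Strauss \cite{CS07} studied variational notions of stability. Hur and Lin \cite{HL} showed that small waves inherit the instability of certain unstable shear flows. Liu and Zeng \cite{LZ} analyzed the spectrum of monotone shear flows with a flat surface, including the high-frequency eigenvalues. Case (i) of Theorem \ref{thm-gen} is a finite-amplitude counterpart of the short-wave instability of such flows. For the opposite sign of $\gamma'$, which Theorem \ref{thm-main} and Corollary \ref{cor-small} include, the instability we find is created by the wave itself. We know of no earlier proof of two-dimensional spectral instability for waves of arbitrary amplitude with a general vorticity function.

\subsection{Main contributions and strategy of proof}
At a large frequency $\omega$ there are two surface modes, with energies of opposite signs. On a non-flat wave each of them has infinitely many harmonics, and these resonate with particles on streamlines just below the surface. A flux identity in the spirit of Miles \cite{Miles} shows that one mode grows, at a rate proportional to $\sum_j|\gamma'(\Psi_j)||\cC_j|^2$. Here $\cC_j$ is the amplitude of the resonant harmonic on the $j$-th critical streamline. This kind of mechanism is familiar for parallel flows \cite{Cairns}.

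The difficulty is to prove that the $\cC_j$ do not all vanish. They are Fourier coefficients of order at least $\sqrt\omega$ of analytic functions, so no expansion in powers of $1/\omega$ detects them. We proceed in four steps.
\begin{enumerate}
\item We construct the surface modes in a thin layer, up to errors $e^{-K\sqrt{|\omega|}}$ with $K$ arbitrarily large. They depend holomorphically on a parameter $\theta\approx\pm\sqrt\omega$ in a large complex region (Section \ref{sec-layer}).
\item At a complex value of $\theta$, a suitable combination of the $\cC_j$ is an integral with one real saddle point, so it is not small. The two-constants theorem carries this bound to a real $\theta$ (Section \ref{sec-coupling}).
\item A second subharmonicity argument reaches a prescribed Floquet exponent. A complex deformation, in the manner of Aguilar and Combes \cite{AC}, then gives an exact eigenvalue (Section \ref{sec-eig}).
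\item The saddle point exists under a condition on the harmonic measure of a plane curve attached to the surface. We verify this condition for all the waves in our theorems (Section \ref{sec-geom}).
\end{enumerate}

\subsection{Notation}
The large parameter is $X\asymp\sqrt{|\omega|}$, and $R=KX$. The auxiliary parameters are fixed in the order $K_0$, $K_1$, $L_0$, $\delta$, $K_2$, $K$, and then $X\to\infty$. Constants $c,C$ may depend on them, but not on $X$ or $\xi$. Numbered constants, and constants in exponents such as $e^{CX}$, do not depend on $K$. The symbol $\oint$ denotes integration over one period of a streamline, and $\D(\theta,r)$ is a disc. All the potential theory that we use can be found in \cite{Ransford}.

\section{Spectral preliminaries}\label{sec-prelim}

Until the end of Section \ref{sec-eig} we assume that $\gamma$ is non-constant, $a>0$, and $T'\neq0$ on $[0,m]$. We choose the unit of time so that $\oint_\Sigma\sqrt a\,dt=2\pi$.

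\subsection{A surface equation}
Put $\lambda=-i\omega$. Given a Floquet function $\phi$ on $\Sigma$, consider
\begin{equation}\label{interior}
\Delta\psi+\gamma'(\Psi)(\psi+i\omega\chi)=0,\quad(\cD-i\omega)\chi=\psi\quad\text{in }\Omega,\qquad\nabla\Psi\cdot\nabla\psi=\cD\phi\quad\text{on }\Sigma,
\end{equation}
with $\psi=0$ on the bed. On $\Sigma$ set
\begin{equation}\label{res}
\mu=-a^{-1}\big((\lambda+\cD)\phi+\gamma_0\psi\big),\qquad\cR=\cD\psi-(\lambda+\cD)\mu .
\end{equation}
If $\cR=0$, then $(\psi,\mu)$ solves \eqref{lin}. This solution is nonzero if $\phi\ne0$ and $\Re\lambda>0$.

\subsection{Complex coordinates near the surface}
Let $T_*=T(0)/2\pi$, and label the streamlines by $I\in[0,I_b]$, where $T/2\pi=T_*+\sigma I$. Put $c_0=1/I'(0)>0$, the prime denoting $d/d\Psi$. Let $\tau$ be the travel time from the line $x=0$, and let $\varpi=2\pi\tau/T$ be the corresponding angle.

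Extend $w=\int_0^\tau\sqrt a\,d\tau$ from $\Sigma$ as a holomorphic function of $z=x+iy$. Since $\Psi_{\bar z}=iW/2\ne0$, the pair $(w,I)$ is a coordinate system on the complexification of a neighborhood of $\Sigma$. Real analytic periodic functions become holomorphic functions of $(w,I)$, for small $|\Im w|$ and $|I|$, with period $2\pi$ in $w$. In these coordinates
\[
\cD=\alpha\p_w,\qquad\p_{\bar z}=I_{\bar z}\p_I,\qquad\p_z=I_z(\p_I+\nu\p_w),\qquad\alpha=Ww_z,\quad\nu=w_z/I_z .
\]
On $\Sigma$ we have $\alpha=\sqrt a$ and $\nu/\alpha=2ic_0/q^2$. Moreover,
\begin{equation}\label{normal}
\nabla\Psi\cdot\nabla=i\cD+q^2I'\p_I .
\end{equation}
Define
\[
B(w)=i\p_I\tau(w,0),\qquad b(w)=B(w)-i\sigma w,\qquad b^*(w)=\overline{b(\bar w)} .
\]
The function $b$ is periodic, because $\tau-(T_*+\sigma I)w$ is. For real $w$,
\begin{equation}\label{B}
\Re B=\frac{c_0}{q^2},\qquad B'=c_0\frac{i\gamma_0-2\dot W/W}{q^2\sqrt a},\qquad\Im B'=c_0\frac{\gamma_0-2\dot\Theta}{q^2\sqrt a}.
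\end{equation}
The first identity expresses $\tau_z=\overline{\tau_{\bar z}}$. For the second, $\p_w\tau=1/\alpha$ gives $\alpha B'=-2c_0W_{\bar z}/W^2$, and we use $\dot W=WW_z+\overline WW_{\bar z}$ with $W_z=i\gamma/2$.

We look for solutions of \eqref{interior} of the form
\begin{equation}\label{ansatz}
\psi=e^{i\cS}F(w,s),\qquad\phi=e^{i\cS}f(w),\qquad s=\omega I,\qquad\cS=\omega\tau+(\theta-\sigma s)w,
\end{equation}
with $F$ and $f$ periodic in $w$. They are multiplied by $e^{2\pi ik}$ under $x\mapsto x-L$, where $k=\theta+T_*\omega$. We have $\chi=e^{i\cS}\cK F$, with
\[
\cK F=\big(\p_w+i(\theta-\sigma s)\big)^{-1}(F/\alpha).
\]
The operator $\cK$ has simple poles at the critical layers
\[
s_j=\sigma\theta+j,\qquad j\in\Z .
\]
Put $\p_I\psi=\omega e^{i\cS}G$. Note that $i\p_s\cS=b+O(I)$ and $i\nu/\alpha=-b-b^*+O(I)$. Hence the first equation in \eqref{interior} becomes
\begin{equation}\label{system}
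\begin{gathered}
\p_sF+(b+\omega^{-1}sn_1)F=G,\qquad\p_sG-b^*G=\omega^{-1}\mathcal M,\\
\mathcal M=n_2\cK F+\omega^{-1}n_3F+(n_4+sn_5+\theta n_6)G+n_7\p_wG .
\end{gathered}
\end{equation}
Here the $n_l$ are fixed holomorphic periodic functions, evaluated at $(w,s/\omega)$, and $n_2=-i\gamma'/|\nabla I|^2$.

\subsection{Study of the surface operator}
Suppose that $F(\cdot,0)=-if+Ef$ for a linear operator $E$. Let $\kappa\in\R$ be the mean in $w$ of $(\gamma_0+a)/(2\sqrt a)$, and put
\[
\theta'=\theta-\kappa,\qquad f=\fe v,\qquad\fe=a^{1/4}\exp\Big(i\int_0^w\Big(\frac{\gamma_0+a}{2\sqrt a}-\kappa\Big)\Big).
\]
On $\Sigma$, conjugation by $e^{i\cS}$ turns $\lambda+\cD$ into $\sqrt a(\p_w+i\theta)$. Therefore $\cR=e^{i\cS}\fe\,\cH v$, where
\begin{equation}\label{hill}
\cH=(\p_w+i\theta')^2+\omega+\cP,\qquad\cP=Q+\fe^{-1}\Big(i\omega+\sqrt a(\p_w+i\theta)\big(1+\tfrac{\gamma_0}a\big)\Big)E\fe,
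\end{equation}
and $Q$ is a fixed analytic periodic function.

For $\rho\ge0$ let $\|v\|_\rho^2=\sum\cosh(2\rho n)|v_n|^2$, where the $v_n$ are the Fourier coefficients. In this norm, multiplication by a holomorphic function is bounded by its supremum on $|\Im w|\le\rho$. Let $|v|$ and $|v|_*$ be the norms obtained by inserting the weights $\mathsf w_n$ and $\mathsf w_n^{-1}$ in the sum, where $\mathsf w_n=X+|n(n+2\theta')|$.

\begin{lemma}\label{lem-red}
Let $|\theta|\asymp X$, $\dist(2\theta',\Z)\ge\delta$ and $|\omega-\theta'^2|\le\sqrt X$. Then
\begin{equation}\label{weights}
|n+\theta|\le C\mathsf w_n,\qquad|n+\theta|^2\le CX\mathsf w_n .
\end{equation}
Suppose also that $|\cP v|_*\le CX^{-1}|v|$ for all $v$. Then there is a unique $v$ of mean $1$ such that $\cH v$ is a constant $\fd$. We have
\[
\fd=\omega-\theta'^2+O(1),\qquad\|v-1\|_\rho=O(X^{-1}),
\]
and every $\tilde v$ of mean $1$ satisfies $|\fd|+|\tilde v-v|\le C\sqrt X\,|\cH\tilde v|_*$.
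\end{lemma}

\begin{proof}
For $n\ne0$, both $|n|$ and $|n+2\theta'|$ are at least $\min(1,\delta)$, and the larger one is at least $\max(|n|,|\theta'|)$. This gives \eqref{weights} and $|\omega-(n+\theta')^2|\asymp\mathsf w_n$. So the compression $\cH_\perp$ of $\cH$ to functions of mean zero has a uniformly bounded inverse from $|\cdot|_*$ to $|\cdot|$. Thus $v=1-\cH_\perp^{-1}(\cP1)_\perp$, $|v-1|\le CX^{-1/2}$, and $\fd=\omega-\theta'^2+(\cP v)_0$. Finally, $\tilde v-v=\cH_\perp^{-1}(\cH\tilde v)_\perp$ and $\fd=(\cH\tilde v)_0-(\cP(\tilde v-v))_0$.
\end{proof}

\subsection{The instability criterion}
Let $\Gamma$ be the closed curve $\zeta(w)=e^{-B(w)}$, $w\in\R/2\pi\Z$. It winds $-\sigma$ times around $0$ and may cross itself. Let $\cU$ be the component of $\mathbb C\setminus\Gamma$ containing $0$. It is bounded and simply connected. Let $\mathcal G$ be its Green function with pole at $0$, extended by zero.

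Call $w_0\in\R$ \emph{simple} if $\zeta'(w_0)\ne0$ and $\zeta(w_0)$ has no other preimage in $\R/2\pi\Z$. Call it \emph{exposed} if moreover $\zeta(w_0)\in\p\cU$. The winding number jumps across $\Gamma$ at such a point, so exactly one side belongs to $\cU$. By reflection and Hopf's lemma, for complex $w$ near $w_0$,
\[
\mathcal G(\zeta(w))=\big(\fh+O(|w-w_0|)\big)(\epsilon\Im w)_+,\qquad\epsilon=\epsilon(w_0)\in\{\pm1\},\quad\fh=\fh(w_0)>0 .
\]

\begin{theorem}\label{thm-crit}
The wave is fully unstable if one of the following holds.
\begin{itemize}
\item[(A)] $\sigma\gamma'(\Psi)<0$ for small $\Psi>0$, and there is an exposed point.
\item[(B)] There is an exposed point with $\epsilon=-\sigma$ and $\fh>1$.
\end{itemize}
\end{theorem}

The proof occupies Sections \ref{sec-layer}--\ref{sec-eig}. We let $\iota$ be the sign of $-\gamma'(\Psi)$ for small $\Psi>0$.

\section{Surface modes in a thin layer}\label{sec-layer}

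\subsection{Construction}
Let $\cZ=\Z\cup(\kappa+\frac12\Z)$. For small $\delta>0$, let $\cA_\delta$ be the set of $\theta$ with $X/K_0<|\theta|<K_0X$ such that
\[
\Im\theta<-\delta,\qquad\text{or}\qquad\Im\theta<\tfrac12\ \text{ and }\ \dist(\Re\theta,\cZ)>\delta .
\]
We take $K\ge4K_0$. Fix $\rho>0$ and $0<c_1\le\rho/4$ so that all coefficients are holomorphic, and $\Re b\ge2c_1$, on $|\Im w|\le\rho$. Put $\varrho=e^{-c_1R/4}$.

Let $\Pi$ be the projection onto the Fourier modes $|n|\le R$. The \emph{layer system} is \eqref{system} with $\p_wG$ replaced by $\p_w\Pi G$. It is an ordinary differential equation in $s$ whose coefficients are bounded operators, away from the poles $s_j$. For each $l$, the truncation error is controlled by
\begin{equation}\label{trunc}
\sup_{|\Im w|\le\rho/2}|\p_w^l(1-\Pi)G|\le Ce^{-c_1R}\|G\|_\rho .
\end{equation}
We solve the layer system on the polygonal path $0\to i\sigma\to i\sigma+R$, under the conditions
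\begin{equation}\label{bc}
F(0)=-if+Ef,\quad Ef=\big(1+\omega^{-1}\sqrt a(\theta-i\p_w\Pi)\big)^{-1}\frac{q^2}{c_0}G(0),\qquad G(i\sigma+R)=0 .
\end{equation}
By \eqref{normal}, the first condition is the Neumann condition in \eqref{interior}, up to truncation. Put
\[
d(s)=\min\big(1,\min_j|s-s_j|\big),\qquad\mathsf E(s)=\exp\big(C_1|\Im s|+C_1(\Re s)_-\big),\qquad C_1=\sup|b|+2 .
\]

\begin{prop}\label{prop-layer}
Let $\theta\in\cA_\delta$, $|\omega-\theta'^2|\le\sqrt X$ and $\|f\|_\rho\le1$. The layer system has a unique solution satisfying \eqref{bc}. It is holomorphic in $(\theta,\omega)$, and $\|Ef\|_\rho\le CX^{-2}$. It continues to the rectangle $|\Re s|\le R$, $\Im\theta\le\sigma\Im s\le R$, with the poles removed, and there
\begin{equation}\label{bound}
\|F(s)\|_\rho+d(s)^{1/2}\|G(s)\|_\rho\le Ce^{-c_1(\Re s)_+}\mathsf E(s).
\end{equation}
As $s\to s_j$ with bounded $\arg(s-s_j)$,
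\begin{equation}\label{log}
F(s)=F(s_j)+O(d^{1/2}),\qquad G(s)=\frac{\sigma\gamma'e^{i\sigma jw}}{2\pi\omega|\nabla I|^2}\,\cC_j\log(s-s_j)+G_j+O(d^{1/2}),
\end{equation}
for some function $G_j$. The coefficients are taken at $I=s_j/\omega$, and
\begin{equation}\label{defC}
\cC_j=\int_0^{2\pi}e^{-i\sigma jw}\frac{F(w,s_j)}{\alpha(w,s_j/\omega)}\,dw .
\end{equation}
\end{prop}

\begin{proof}
Let $\Lambda=\exp(-\omega^{-1}\int_0^ss'n_1\,ds')$. Since $R^2/|\omega|$ is bounded, $\Lambda^{\pm1}$ are bounded for $|s|\le4R$. For any base point $s_e$, the system reads
\begin{equation}\label{duhamel}
\begin{aligned}
F&=e^{-sb}\Lambda F(0)+\cJ_0G,&\cJ_0G&=\Lambda(s)\int_0^se^{(s'-s)b}\Lambda(s')^{-1}G(s')\,ds',\\
G&=e^{(s-s_e)b^*}G(s_e)+\omega^{-1}\cJ_1\mathcal M,\quad&\cJ_1\mathcal M&=\int_{s_e}^se^{(s-s')b^*}\mathcal M(s')\,ds' .
\end{aligned}
\end{equation}
Take $s_e=i\sigma+R$, and use the norm $\sup e^{c_1\Re s}\|\cdot\|_\rho$ along the path. The path stays at distance at least $\delta$ from the poles, so $\cK$, $\cJ_0$ and $\cJ_1$ are bounded. Hence
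\[
\|F\|\le C(\|f\|_\rho+\|G\|),\qquad\|G\|\le CX^{-2}\|F\|+CX^{-1}\|G\| .
\]
A Neumann series gives the solution, its holomorphy and the bound on $E$.

Continue the solution horizontally along $\Im s=\sigma$, and then vertically. The coefficient of the system has norm at most $C_1+CX^{-2}/d(s)$. Gronwall's lemma gives the bound in \eqref{bound} for $d^{1/2}(F,G)$, and integrating the equation for $F$ removes the factor $d^{1/2}$ from $F$. The same argument applies on small circles around $s_j$. This proves the expansion of $F$ in \eqref{log}. It follows that
\[
\cK F=\frac{i\sigma\,\cC_je^{i\sigma jw}}{2\pi(s-s_j)}+O(d^{-1/2}),
\]
and the expansion of $G$ follows by integration.
\end{proof}

By \eqref{hill}, \eqref{weights} and the bound on $E$, Lemma \ref{lem-red} applies. By Rouch\'e's theorem, $\fd$ has exactly one zero $\omega(\theta)$ in the disc $|\omega-\theta'^2|<\sqrt X$. By Cauchy's estimate, $\p_\omega\fd=1+o(1)$ in the disc of half that radius. The zero and the corresponding function $f=\fe v$ are holomorphic on $\cA_\delta$, with
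\begin{equation}\label{omega}
\omega(\theta)=\theta'^2+O(1),\qquad\|f-\fe\|_\rho=O(X^{-1}).
\end{equation}
From now on $F$ and $\cC_j(\theta)$ refer to these choices. For $|j|\le R/2$, the function $\cC_j$ is holomorphic on $\cA_\delta$, because $F(s_j)$ is the locally uniform limit of $F(s_j+i\sigma r)$ as $r\downarrow0$. By \eqref{bound},
\begin{equation}\label{Cbound}
|\cC_j(\theta)|\le Ce^{-c_1(\Re s_j)_+}\mathsf E(s_j).
\end{equation}
The coupling to the critical layers inside the fluid is measured by
\[
N(\theta)=\varrho+\sum_{\Re s_j>0,\ j\le R/2}|\cC_j(\theta)| .
\]
When $\Im\theta$ is bounded, the remaining poles with $0<\Re s_j\le R$ contribute $O(\varrho)$.

\subsection{The flux identity}

\begin{prop}\label{prop-flux}
Given $K_2>0$, let $K$ be large. If $\theta\in\cA_\delta$ is real and $N(\theta)\ge e^{-K_2X}$, then $\iota\Im\omega(\theta)\ge e^{-3K_2X}$.
\end{prop}

\begin{proof}
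Keep $\theta$ and $f$, but solve the layer system with the real frequency $\omega=\Re\omega(\theta)$. The new couplings $\tilde\cC_j$ differ from $\cC_j$ by $O(|\Im\omega(\theta)|)$. For $s\in[0,R]$ not a pole, define on the real streamline $I=s/\omega$
\[
\mathfrak F(s)=\Im\oint\bar\psi\,\nabla\Psi\cdot\nabla\psi\,d\tau .
\]
Since $\psi=(\cD-i\omega)\chi$, the integral $\oint\bar\psi\chi\,d\tau$ is purely imaginary. By Green's formula and \eqref{interior}, $\mathfrak F$ is constant between the poles, up to the error \eqref{trunc}.

When $s$ passes $s_j$ on the side $\sigma\Im s>0$, the logarithm in \eqref{log} changes by $-i\pi\sigma$. By \eqref{normal}, $\nabla\Psi\cdot\nabla\psi$ then changes by $-i\gamma'\tilde\cC_je^{i\omega\tau}/(2I')$. On the critical streamline, $\oint\psi e^{-i\omega\tau}d\tau=\tilde\cC_j$ by Cauchy's theorem. So $\mathfrak F$ jumps by $-\gamma'|\tilde\cC_j|^2/(2I')$. Near $s=R$ and away from the poles, $\mathfrak F=O(\varrho)$.

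On $\Sigma$, the definitions \eqref{res} give
\[
\oint\bar\psi\,\cD\phi=-\oint a|\mu|^2-\gamma_0\oint\bar\mu\psi-\oint\overline\cR\phi .
\]
The function $n=(\psi-\mu)/\lambda$ is $O(X^{-1})$ and satisfies $\mu=\cD n-\cR/\lambda$. Since $\lambda\oint n\,\overline{\cD n}$ is real, $\Im\oint\bar\mu\psi=O(X^{-1}\sup|\cR|)$.

For fixed $v$, we have $\cP v=O(1)$ on the disc $|\omega-\theta'^2|<\sqrt X$, so $\p_\omega\cH\,v=v+o(1)$. Hence $\cR=-i\Im\omega(\theta)(\phi+o(1))$. Also $\oint|\phi|^2d\tau=2\pi+o(1)$. Altogether,
\[
-(2\pi+o(1))\Im\omega(\theta)=\sum_{0<s_j<R}\frac{\gamma'(\Psi_j)}{2I'(\Psi_j)}|\tilde\cC_j|^2+O(\varrho),
\]
where the critical values satisfy $cX^{-2}\le\Psi_j\le CX^{-1}$. Since $\gamma$ is analytic and non-constant, $-\iota\gamma'(\Psi_j)\ge X^{-C}$.

If $|\Im\omega(\theta)|<e^{-3K_2X}$, the sum has modulus at least $X^{-C}e^{-2K_2X}$, which is impossible for large $K$. So $|\Im\omega(\theta)|\ge e^{-3K_2X}\gg\varrho$, and the identity gives the sign.
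\end{proof}

\section{Analysis of the coupling coefficients}\label{sec-coupling}

The aim of this section is the following lower bound.

\begin{prop}\label{prop-lower}
Assume {\rm(A)} or {\rm(B)}. There are $K_0$ and $K_1$ such that, for large $K$ and $X$, some real $\theta$ satisfies
\[
\iota\theta\in[X,2X],\qquad\dist(\theta,\cZ)>10^{-2},\qquad N(\theta)\ge e^{-K_1X}.
\]
\end{prop}

\subsection{A representation formula}
We shall take combinations of the $\cC_j$ in which exponentially large terms cancel. A bound on the size of $F$ is not enough for this, and we need its structure. Let $\mathsf m$ be Lebesgue measure on $[0,\infty)$ plus a unit mass at $0$, and put
\[
e_r(w,s)=\exp\big(-sb(w-r)-i(\theta-\sigma s)r\big).
\]
This is the disturbance created at $w-r$ and carried to $w$ by the flow.

\begin{lemma}\label{lem-rep}
Let $\theta\in\cA_\delta$ with $\Im\theta\le-1$. For real $w$, $|\Re s|\le R$ and $\Im\theta\le\sigma\Im s\le0$,
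\[
F(w,s)=e^{-sb}\Lambda F(w,0)+\int e_r(w,s)A(w,r,s)\,d\mathsf m(r)+O\big(e^{-c_1R/2}\mathsf E(s)\big).
\]
The amplitude $A$ is measurable and is holomorphic in $|s|<2R$, where $|A|\le CX^{-1/2}(1+r)^{-2}$.
\end{lemma}

The proof is given in Appendix \ref{app-rep}.

\subsection{A peak function}

\begin{lemma}\label{lem-peak}
Let $w_0$ be exposed, and let $\theta_0\in\R$ and $M>0$ satisfy $0<\epsilon\theta_0<M\fh$. Put $j_1=\lceil-(M+\sigma\theta_0)X\rceil$. There are $\delta_1,c_2,C_2>0$ such that, for $\theta=(\theta_0-i\delta_1)X$ and large $X$, there is a sum
\[
\Phi(\beta)=\sum_{j_1\le j\le j_1+(M+1)X}t_je^{-s_j\beta},\qquad\sum|t_j|\le e^{C_2X},
\]
with the following two properties.
\begin{enumerate}
\item For $w\in\R$ and $\beta\in\mathbb C$,
\[
|e^{i\theta w}\Phi(B(w)+\beta)|\le\exp\big(-c_2X\dist(w,w_0+2\pi\Z)^2+C_2X|\beta|\big).
\]
\item In a fixed complex neighborhood of $w_0$ we have $e^{i\theta w}\Phi(B(w))=e^{X\Xi(w)}$, where $\Xi$ is holomorphic, bounded uniformly in $X$, and $\Xi(w_0)=\Xi'(w_0)=0$.
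\end{enumerate}
\end{lemma}

\begin{proof}
Use $w$ as a coordinate near $\zeta(w_0)$. There the hypothesis gives $\theta_0\Im w\le M\mathcal G-c|\Im w|$. So, for small $r$, the harmonic function
\[
V_0=\theta_0\Im w-\Re\big((w-w_0)^2\big)
\]
is at most $M\mathcal G-r^2$ on $|w-w_0|=r$. Define $V=\max(V_0,M\mathcal G-r^2/2)$ in the image of this disc, and $V=M\mathcal G-r^2/2$ in the rest of the $\zeta$-plane. Then $V=V_0$ near $\zeta(w_0)$, and $V<0$ at all other points of $\Gamma$.

The function $V+M\log|\zeta|+r^2/2$ is continuous and subharmonic on $\mathbb C$, and equals $M\log|\zeta|$ for large $\zeta$. It is therefore the logarithmic potential of a positive measure of mass $M$, whose compact support avoids $\zeta(w_0)$. Choose monic polynomials $P_X$ of degree $\lfloor MX\rfloor$, with zeros in this support, whose zero counting measures divided by $X$ converge weakly to this measure. Then
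\[
X^{-1}\log|P_X|\le V+M\log|\zeta|+r^2/2+o(1)
\]
locally uniformly, with equality up to $o(1)$ near $\zeta(w_0)$.

Define $\sum t_j\zeta^j=t_*\zeta^{j_1}P_X(\zeta)(1+t\zeta)^{\lfloor X\rfloor}$, with $t_*$ and $t$ to be chosen. We have
\[
e^{i\theta w}\Phi(B(w))=e^{-\sigma\theta b(w)}\sum t_j\zeta(w)^j,\qquad\log|\zeta(w)|=-\Re b+\sigma\Im w .
\]
So near $w_0$,
\[
\Xi(w)=\mathrm{const}-(w-w_0)^2+i\sigma\delta_1b(w)+\log(1+t\zeta(w))+o(1).
\]
As $\zeta'(w_0)\ne0$, we can choose $t=O(\delta_1)+o(1)$ so that $\Xi'(w_0)=0$. We then choose $t_*$ so that $\Xi(w_0)=0$. This gives (2) and the bound on $\sum|t_j|$.

For small $\delta_1$ and small $\beta$, (1) follows from this expansion when $w$ is near $w_0$. At the other points it follows from $V\le-c$ near the rest of $\Gamma$. For $|\beta|\ge c$ it follows from $\sum|t_j|\le e^{CX}$ and $|s_j|\le CX$, after enlarging $C_2$.
\end{proof}

\begin{lemma}\label{lem-saddle}
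In the setting of Lemma \ref{lem-peak}, $|\sum t_j\cC_j(\theta)|\ge cX^{-1/2}$ if $K_0$, $K$ and $X$ are large.
\end{lemma}

\begin{proof}
Insert Lemma \ref{lem-rep} in \eqref{defC}. For large $K$, the last term of the representation contributes an exponentially small amount. For the other terms we use
\[
e^{-i\sigma jw}e_r(w,s_j)=e^{i\theta(w-r)}e^{-s_jB(w-r)} .
\]
Let $A(s)=\sum A_ns^n$ be holomorphic and bounded in $|s|<2R$. For large $K$ the $s_j$ lie in this disc, so
\[
\sum_jt_jA(s_j)e^{-s_j\beta}=\sum_nA_n(-\p_\beta)^n\Phi(\beta).
\]
Property (1) and Cauchy's estimate on the circle of radius $n/(C_2X)$ give
\begin{equation}\label{cauchy}
|e^{i\theta w}\Phi^{(n)}(B(w))|\le(eC_2X)^ne^{-c_2X\dist(w,w_0+2\pi\Z)^2}.
\end{equation}
Take $K\ge eC_2$. Then the series, multiplied by $e^{i\theta w}$, is at most $2\sup|A|$ times the Gaussian in \eqref{cauchy}. Thus the integral term of Lemma \ref{lem-rep} contributes $O(X^{-1})$.

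The first term has amplitude $A^0(w,s)=\Lambda F(w,0)/\alpha$. By \eqref{omega}, $|A^0|$ is bounded above and below, and $A^0$ is uniformly Lipschitz in $w$. Put $w=w_0+u/\sqrt X$ and $s_*=i\theta/B'(w_0)$. For fixed $n$ and $u$, property (2) gives
\[
X^{-n}e^{i\theta w}(-\p_\beta)^n\Phi(B(w))=(s_*/X)^ne^{\Xi''(w_0)u^2/2}+o(1).
\]
By \eqref{cauchy}, $|s_*|\le R$, and dominated convergence applies in $n$ and $u$. The first term therefore contributes
\[
X^{-1/2}\Big(A^0(w_0,s_*)\int_\R e^{\Xi''(w_0)u^2/2}\,du+o(1)\Big).
\]
Since $\Xi''(w_0)$ is bounded and has real part at most $-2c_2$, the integral is bounded away from zero.
\end{proof}

\subsection{Proof of Proposition \ref{prop-lower}}
In case (A) we have $\sigma\iota=1$. Take $M=\frac14$ and $0<\epsilon\theta_0<\frac14\min(1,\fh)$, so that $j_1\ge-X/2$. In case (B), take $M$ so large that $M+3<M\fh$, and $\theta_0=-\sigma(M+3)$, so that $j_1\ge3X$. In both cases, $s_j>0$ whenever $j\ge j_1$ and $\iota\theta\in[X,2X]$.

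Choose $K_0\ge4$ so that $\theta_*=(\theta_0-i\delta_1)X$ lies in $\mathcal O=\cA_{1/100}\cap\{\Im\theta<0\}$. Let $\mathcal I$ be the set of real $\theta$ with $\iota\theta\in[X,2X]$ and $\dist(\theta,\cZ)>10^{-2}$.

The harmonic measure of $\mathcal I$ in $\mathcal O$ is bounded below on the segment $\iota[X,2X]-i$, by comparison with domains of unit size. By scaling, the harmonic measure of this segment in $\mathcal O\cap\{\Im\theta<-1\}$ is bounded below at $\theta_*$. So $\mathcal I$ has harmonic measure at least $c_3>0$ at $\theta_*$.

For the indices $j$ occurring in $\Phi$, \eqref{Cbound} gives $|\cC_j|\le e^{C_3X}$ on $\mathcal O$. If $N<e^{-K_1X}$ on $\mathcal I$, the two-constants theorem yields
\[
\Big|\sum t_j\cC_j(\theta_*)\Big|\le e^{(C_2+C_3-c_3K_1)X}.
\]
For $K_1>(C_2+C_3)/c_3$ this contradicts Lemma \ref{lem-saddle}.\qed

\section{Eigenvalues with a given Floquet exponent and proof of Theorem \ref{thm-crit}}\label{sec-eig}

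Let $k(\theta)=\theta+T_*\omega(\theta)$ and $\delta<10^{-4}$. By \eqref{omega},
\begin{equation}\label{kprime}
k'(\theta)=2T_*\theta+O(1)
\end{equation}
when $\iota\Re\theta\in[X/3,7X/2]$, $|\Im\theta|\le\frac14$ and $\dist(\Re\theta,\cZ)\ge10^{-3}$. Fix $\xi\in\R$. Call a real $\theta$ a \emph{node} if
\[
\iota\theta\in[X/2,3X],\qquad\dist(\theta,\cZ)\ge\tfrac1{200},\qquad\Re k(\theta)\in-\xi+\Z .
\]
On each interval allowed by the first two conditions, the nodes have spacing $\asymp1/X$.

\begin{prop}\label{prop-node}
Assume {\rm(A)} or {\rm(B)}. There is $K_2$ such that, for large $K$ and $X$ and for every $\xi$, some node satisfies $N(\theta)\ge e^{-K_2X}$.
\end{prop}

\subsection{Reflection across the real axis}
The construction of Section \ref{sec-layer} works equally on the path $0\to-i\sigma\to-i\sigma+R$, for $\bar\theta\in\cA_\delta$. We mark the resulting objects with $-$, and the original ones with $+$. Put
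\[
N_J^\pm=\varrho+\sum_{J\le j\le R/2}|\cC_j^\pm| .
\]

\begin{lemma}\label{lem-compare}
Fix $L_0\ge10$. If $\theta,\bar\theta\in\cA_\delta$ and $\Re s_J\ge-2L_0$, then $N_J^\mp\le X^C(N_J^\pm+N^\pm)$. In particular, $N^\mp\le X^CN^\pm$.
\end{lemma}

\begin{proof}
Continue the $+$ solution vertically from $\Im s=\sigma$ to $\Im s=-\sigma$. It has a jump $(F^\flat,G^\flat)$ along the vertical cut from each $s_j$ to the second line. The jump solves the layer system along the cut. By \eqref{log}, $F^\flat\to0$ and $G^\flat$ has a limit of size $O(|\cC_j^+|)$ at $s_j$. Thus $\|F^\flat\|_\rho\le C|s-s_j|\sup\|G^\flat\|_\rho$, which compensates for the pole of $\cK$. By Gronwall's lemma, the jump is $O(|\cC_j^+|)$ along the whole cut.

Compare this continuation with the $-$ solution having the same $f^+$ and $\omega^+$. On the reflected path the difference satisfies \eqref{duhamel} and \eqref{bc} with $f=0$. The only sources are the jumps at the poles with $\Re s_j>0$ and an end value $O(\varrho)$. The estimates of Proposition \ref{prop-layer}, in the unweighted supremum norm, bound the difference by $CN^+$. Continuing to the left and then to $s_j$, with $j\ge J$, we find that the two values of $F(s_j)$ differ by $O(N^++N_J^+)$.

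The bound at $s=0$ also gives $|\cH^-v^+|_*\le X^CN^+$ at $\omega=\omega^+$. By Lemma \ref{lem-red} and $\p_\omega\fd^-=1+o(1)$, the pairs $(\omega^\pm,f^\pm)$ differ by at most $X^CN^+$. This proves one inequality, and the other is symmetric.
\end{proof}

\subsection{Proof of Proposition \ref{prop-node}}
Let $L_0\ge10$ be large, and put
\[
\mathsf S(\theta)=\big(\sin(\pi\theta)\sin(2\pi\theta')\big)^{\lfloor X/L_0\rfloor},\qquad\mathcal T=\{|\Im\theta|<\delta,\ \dist(\Re\theta,\cZ)>\delta\}.
\]
The factor $\mathsf S$ will neutralize the \emph{holes}, by which we mean the closed squares of side $2\delta$ centered at the points of $\cZ$.

\emph{Step 1: a nearly maximal point.} At the point given by Proposition \ref{prop-lower}, $|\mathsf S|N^+\ge e^{-(K_1+1)X}$. On $\mathcal T$ this quantity is at most $e^X$. As long as it is possible, move within $\mathcal T$, by at most $L_0$, to a point where it is $X$ times larger. This stops after $O(X/\log X)$ moves. We reach $\theta_\sharp\in\mathcal T$, within $o(X)$ of the starting point, such that
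\[
\ell:=|\mathsf S(\theta_\sharp)|N^+(\theta_\sharp)\ge e^{-(K_1+1)X},\qquad|\mathsf S|N^+\le X\ell\quad\text{on }\mathcal T\cap\D(\theta_\sharp,L_0).
\]
Let $p=\sigma\Re\theta_\sharp$. Put $r=\frac14$ if $[p,p+\frac14]$ contains no integer, and $r=1$ otherwise. Let $J$ be the least integer with $J+p+r>0$. Since $(p+r/4,p+r]$ contains no integer,
\begin{equation}\label{NJ}
N^\pm\le N_J^\pm\ \text{ in }\D(\theta_\sharp,r),\qquad N_J^\pm\le N^\pm\ \text{ for real }\theta\text{ with }\sigma\theta>p+r/4 .
\end{equation}

\emph{Step 2: gluing.} For $\ell'\ge\ell e^{-X}$, the functions $u^\pm=\log(|\mathsf S|N_J^\pm+\ell')$ are subharmonic where they are defined. Suppose that $|u^+-u^-|\le C\log X$ on the part of $\mathcal T$ in some disc contained in $\D(\theta_\sharp,L_0)$. Put
\[
\tilde u^\pm=u^\pm\mp C\delta^{-1}\log X\,\Im\theta .
\]
Take $\tilde u^+$ for $\Im\theta\le-\delta$, $\tilde u^-$ for $\Im\theta\ge\delta$, and their maximum in $\mathcal T$. The result is subharmonic in the disc minus the holes.

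Near the holes we have $|\mathsf S|N_J^\pm\le\ell e^{-X}$, by \eqref{Cbound}, if $\delta$ is small in terms of $K_1$ and $L_0$. Taking the maximum with a constant $\log\ell'+O(\log X)$ thus gives a subharmonic function $u$ on the whole disc. Off the holes, $u=u^\pm+O(\log X)$ for $\pm\Im\theta<\delta$.

\emph{Step 3: an upper bound.} By Lemma \ref{lem-compare} and Step 1, Step 2 applies on $\D(\theta_\sharp,L_0)$ with $\ell'=\ell$. We have $u-\log\ell\le(K_1+20)X$ on this disc. By \eqref{NJ}, $u-\log\ell\le O(\log X)$ on the real slit $\sigma\theta\ge p+1$. Seen from $\D(\theta_\sharp,1)$, the outer circle of the slit disc has harmonic measure $O(L_0^{-1/2})$. Given $\varepsilon_1>0$, we can therefore choose $L_0$ so that
\begin{equation}\label{upper}
|\mathsf S|N_J^\pm\le\ell e^{\varepsilon_1X}\quad\text{in }\D(\theta_\sharp,1)\cap\{\pm\Im\theta<\delta\},\text{ off the holes}.
\end{equation}

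\emph{Step 4: interpolation.} By Lemma \ref{lem-compare} and \eqref{NJ}, Step 2 also applies on $\D(\theta_\sharp,r)$ with $\ell'=\ell e^{-X}$. The new function $u$ satisfies
\begin{equation}\label{ubounds}
u\le\log\ell+2\varepsilon_1X,\qquad u(\theta_\sharp)\ge\log\ell-O(\log X).
\end{equation}
The real interval $p+r/4<\sigma\theta<p+3r/4$ contains at most two points of $\cZ$. So it contains an interval of radius $10^{-2}$ that avoids $\cZ$. Let $\theta_\flat$ be its center. For $J\le j\le R/2$, the functions $\mathsf S\cC_j^+$ are holomorphic on $\D(\theta_\flat,\frac1{200})$. By \eqref{upper} and Lemma \ref{lem-compare}, they are bounded there by $\ell e^{2\varepsilon_1X}$.

Suppose that $N<e^{-K_2X}$ at every node. Interpolate $\mathsf S\cC_j^+$ at the $\asymp X$ nodes in $\D(\theta_\flat,10^{-4})$. By \eqref{NJ}, Lagrange's formula and Hermite's remainder formula,
\[
|\mathsf S\cC_j^+|\le e^{(C_4-K_2)X}+\ell e^{(2\varepsilon_1-2c_4)X}\quad\text{on }\D(\theta_\flat,10^{-4}),
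\]
where $C_4$ and $c_4\in(0,1)$ depend only on $T_*$. Take $\varepsilon_1<c_4/4$ and $K_2\ge C_4+K_1+2$. For large $K$, we get $u\le\log\ell-c_4X$ on this small disc. The two-constants theorem gives $u(\theta_\sharp)\le\log\ell+(2\varepsilon_1-c_5)X$, where $c_5>0$ depends only on $T_*$. If $\varepsilon_1<c_5/4$, this contradicts \eqref{ubounds}.\qed

\subsection{The problem in the whole fluid}
Let $\theta$ be the node given by Proposition \ref{prop-node}, and fix $k=\Re k(\theta)$. By \eqref{omega} and \eqref{kprime}, the equation $k(\theta_1)=k$ has a solution
\[
\theta_1=\theta-\frac{i\Im\omega(\theta)}{2\theta}\big(1+O(X^{-1})\big).
\]
Put $\omega_1=\omega(\theta_1)=(k-\theta_1)/T_*$. By Proposition \ref{prop-flux}, $\Im\omega(\theta)$ and $\theta$ have the same sign, and
\begin{equation}\label{omega1}
e^{-4K_2X}\le\Im\omega_1\le C/X .
\end{equation}
We shall find an exact eigenvalue near $-i\omega_1$. From now on $\theta=k-T_*\omega$, and $\omega$ ranges over the box $\mathcal B=\{|\Re(\omega-\omega_1)|<c_6,\ 0<\Im\omega<c_6\}$. We take $c_6$ so small that $\dist(\theta,\cZ)\ge10^{-3}$ on $\mathcal B$.

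Write \eqref{interior} in weak form in the coordinates $(\varpi,I)$, on the space of $H^1$ functions that vanish on the bed and have Fourier modes $e^{il\varpi}$ with $l\in k+\Z$. In this form, replace $I$ by
\[
\tilde I=I+tI(I_b-I),\qquad t=i\sigma\delta_0,
\]
and transform $dI$ and $\p_I$ accordingly. We fix $\delta_0>0$ small, depending only on the wave. The deformed Dirichlet form is then coercive for $|t|\le\delta_0$, uniformly in $k$.

\begin{lemma}\label{lem-full}
For $\omega\in\mathcal B$, the deformed problem has a uniformly bounded inverse. Write its solution on $\Sigma$ as $-i\phi+\cE\phi$, and define $\cP$ by \eqref{hill} with $E=e^{-i\cS}\cE e^{i\cS}$. Then, with $\rho=0$ and $k$ fixed,
\[
|\cP v|_*+|\p_\omega\cP\,v|_*\le CX^{-1}|v| .
\]
If $\cH v=0$ for some $v\ne0$, then $-i\omega$ is an eigenvalue with Floquet exponent $\xi$.
\end{lemma}

\begin{proof}
\emph{The vorticity term.} It acts on $e^{il\varpi}$ as multiplication by $\gamma'l/D_l$, where $D_l=l-\omega(T_*+\sigma\tilde I)$. For $I\le I_b/2$ we have both $|D_l|\ge cX^2I$ and $|D_l|\ge10^{-3}-CX^2I$. For $I\ge I_b/2$ we have $|D_l|\ge cX^2(I_b-I)$. Hence
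\[
|D_l|\ge c\min\big(1,X^2(I_b-I)\big).
\]
For $l\asymp X^2$, the multiplier and its $\omega$-derivative are thus at most $CX^2+CX^{-2}(I_b-I)^{-2}$. For the other $l$ we have $|D_l|\ge c(|l|+X^2)$, and they are at most $C|l|X^{-2}$. By Hardy's inequality, the vorticity term and its derivative are forms of norm $O(X^{-2})$ on $H^1$.

This proves invertibility. It also gives $\cE=\cE_0+\cE_1$, where $\cE_0$ corresponds to the Laplacian, and $\cE_1$ and $\p_\omega\cE_1$ are $O(X^{-2})$ on $H^{1/2}$.

\emph{Independence of $t$.} For small real $t$ the deformation is a change of variables that fixes the boundary. By analyticity, $\cE_0$ does not depend on $t$. The same holds for $\cE$ when $\Im\omega>c_6/2$, since then $|D_l|\ge c$ and the problem is invertible for all $t\in[0,i\sigma\delta_0]$.

\emph{The bound on $\cP$.} Map $\Omega$ conformally onto a strip of depth $\tilde h$, with boundary coordinate $\tilde x$ of period $2\pi$, increasing along the flow. Then $\cE_0$ is the Fourier multiplier $i(1-\tanh(\tilde hl'))$ on the modes $e^{il'\tilde x}$. It is exponentially small for large positive $l'$. By non-stationary phase, for $l>k/2$ the function $e^{il\varpi}$ has coefficients $O((l+|l'|)^{-\infty})$ on the modes $l'\le cl$. So, up to $O(X^{-\infty})$, both $\cE_0$ and its adjoint only see the part $\phi_-$ of $\phi$ with $l\le k/2$.

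Put $[\phi]=X\|\phi\|_{L^2}+\|(\cD-i\omega)\phi\|_{L^2}$. On $\Sigma$ we have $\cD=T_*^{-1}\p_\varpi$, so
\[
\|\phi\|_{H^{1/2}}+X\|\phi_-\|_{H^{1/2}}+X^2\|\phi_-\|_{L^2}\le C[\phi].
\]
Consequently
\[
\Big|\oint\big(\cD\cE\phi+\gamma_0(\lambda+\cD)a^{-1}\cE\phi\big)\overline{\tilde\phi}\,d\tau\Big|\le CX^{-2}[\phi][\tilde\phi].
\]
If $\phi$ is $e^{i\cS}v$ times a fixed smooth periodic function, then $[\phi]\le C\sqrt X|v|$ by \eqref{weights}. The same holds with $e^{i\bar\cS}$ in place of $e^{i\cS}$. This proves the bound on $\cP$. The bound on $\p_\omega\cP$ follows in the same way, since $\p_\omega\cS=\tau-T_*w$ is a fixed periodic function on $\Sigma$.

\emph{Return to $t=0$.} Let $\cH v=0$ at some point of $\mathcal B$, and fix the corresponding $\phi$. By the analytic Fredholm theorem, the solution $\psi$ of the undeformed problem is meromorphic on $\mathcal B$. By analytic continuation from $\Im\omega>c_6/2$, its trace is the holomorphic function $-i\phi+\cE\phi$. If $\psi$ is regular at the given point, then $\cR=0$ there and we obtain a nonzero solution of \eqref{lin}. Otherwise its leading Laurent coefficient solves \eqref{interior} with zero Dirichlet and Neumann data on $\Sigma$, so it solves \eqref{lin} with $\mu=0$. In both cases the solution is smooth by elliptic regularity.
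\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-crit}]
On $\D(\omega_1,\frac12\Im\omega_1)$ we have $\omega-\theta'^2=O(1)$. So Lemma \ref{lem-red} applies to the operator of Lemma \ref{lem-full}, and gives a holomorphic function $\fd(\omega)$. By \eqref{weights}, $\p_\omega\cH$ is bounded from $|\cdot|$ to $|\cdot|_*$. Differentiating the formulas in the proof of Lemma \ref{lem-red} gives $|\p_\omega v|\le CX^{-1/2}$ and
\[
\fd'(\omega)=2T_*\theta_1+O(1).
\]

Now take the layer solution \eqref{ansatz} at $(\theta_1,\omega_1)$ and evaluate it at $(\varpi,\tilde I)$. Multiply it by a cutoff in $I$ that equals $1$ for $|\omega_1|I\le R/4$ and $0$ for $|\omega_1|I\ge R/2$. On the support, $\Im w=O(X^{-1})$. The point $s=\omega_1\tilde I$ lies in the rectangle of Proposition \ref{prop-layer}, stays away from the poles, and satisfies $|\Im s|\le2\delta_0I_b\Re s$.

Since $\cS=k\varpi+(\theta_1-\sigma s)(w-\varpi)$, the bound \eqref{bound} shows that the solution is $O(e^{-c_1\Re s/2})$ if $\delta_0$ is small. With \eqref{trunc}, it solves the deformed problem up to $O(e^{-c_1R/10})$. By Lemma \ref{lem-full}, its trace differs from $-i\phi+\cE\phi$ by the same amount in $H^{1/2}$. The layer solution has $\cR=0$, so the last assertion of Lemma \ref{lem-red} gives
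\[
|\fd(\omega_1)|\le X^Ce^{-c_1KX/10}.
\]
For large $K$ this is much smaller than $\Im\omega_1$, by \eqref{omega1}. By Rouch\'e's theorem, $\fd$ has a zero $\omega$ in the disc. Then $\lambda=-i\omega$ is an eigenvalue with Floquet exponent $\xi$, and
\[
\Re\lambda\ge\tfrac12e^{-4K_2X},\qquad X^2/5\le|\Im\lambda|\le10X^2 .
\]
This holds for all large $X$, uniformly in $\xi$.
\end{proof}

\section{Analysis of the instability criterion}\label{sec-geom}

In this section the wave is not flat. On $\Sigma$, Euler's equation reads $\dot W+ig=-iaW$, that is,
\begin{equation}\label{surf}
\dot q=g\sin\Theta,\qquad a=\frac{g\cos\Theta}q-\dot\Theta .
\end{equation}
Crests and troughs are the local minima and maxima of $q$. The analytic function $\Theta$ changes sign at these points. Hence $\dot\Theta\ge0$ near a crest and $\dot\Theta\le0$ near a trough, with isolated zeros.

\subsection{Geometry of the curve $\Gamma$}
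In the next two lemmas we keep the assumptions of Section \ref{sec-prelim}.

\begin{lemma}\label{lem-simple}
All but finitely many points of $\R/2\pi\Z$ are simple. In particular, exposed points exist.
\end{lemma}

\begin{proof}
Normalizing the analytic curve $\Gamma$, we write $\zeta=\hat\zeta\circ\varsigma$. Here $\varsigma$ is a piecewise strictly monotone map onto a circle or an interval, and $\hat\zeta$ is injective outside a finite set. Since $\zeta$ has winding number $\pm1$ around $0$, the target is a circle, and we may assume that $\varsigma$ has degree $1$. It suffices to show that $\varsigma$ is monotone.

If it is not, take a maximal closed interval on which it decreases. At both endpoints $\zeta$ retraces its path, so $q$ has local extrema there. The interval therefore contains a crest and a trough.

Suppose $\gamma_0\le0$. By \eqref{B}, $\Im B$ is strictly decreasing near every crest. So our crest is not an endpoint. As $\varsigma$ has degree $1$, the arc of $\Gamma$ around it is also traversed in the opposite direction. Since $|\zeta|$ determines $q$, this gives a crest near which $\Im B$ increases, a contradiction. If $\gamma_0\ge0$, argue in the same way with the trough.
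\end{proof}

\begin{lemma}\label{lem-onesided}
Suppose that $\epsilon=-\sigma$ at every exposed point and that {\rm(B)} fails. Then $b$ extends to a bounded holomorphic function on $\sigma\Im w<0$.
\end{lemma}

\begin{proof}
The harmonic measure of $\cU$ at $0$ has mass $1$ and no atoms. By Lemma \ref{lem-simple} it is carried by the exposed points, where it equals $\fh\,dw/2\pi$. Since $\fh\le1$, we must have $\fh=1$ at all of them.

Let $Z:\D(0,1)\to\cU$ be conformal with $Z(0)=0$, so that $\mathcal G=-\log|Z^{-1}|$. On an interval of exposed points, $\mathcal G\circ\zeta$ has the same Cauchy data as $-\sigma\Im w$. After a rotation, $\zeta(w)=Z(e^{-i\sigma w})$ on one side of this interval. By continuation this holds in a strip $0<-\sigma\Im w<\rho$. Thus $b=-\log\big(Z(e^{-i\sigma w})e^{i\sigma w}\big)$, which gives the extension.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}
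By Lemma \ref{lem-steady} in Appendix \ref{app-steady}, $a>0$ and $T'<0$. So $\sigma=-1$ and $\Gamma$ winds once around $0$. By Theorem \ref{thm-crit}, it suffices to prove (B).

\emph{Step 1: the winding number of $\Gamma$ is at most $1$ everywhere.} Take a circle centered at $0$ and transversal to $\Gamma$, and consider an excursion of $\Gamma$ inside it. At the start of the excursion $q$ decreases, so $\Theta<0$ by \eqref{surf}. At its end $\Theta>0$. Integrating by parts,
\[
\int\frac{\dot\Theta}{q^2}\,d\tau=\Big[\frac\Theta{q^2}\Big]+2g\int\frac{\Theta\sin\Theta}{q^3}\,d\tau>0 .
\]
Since $\gamma_0\le0$, \eqref{B} shows that $\arg\zeta=-\Im B$ has a positive increment along the excursion.

Replace each excursion by the circular arc with the same increment. The new curve winds once around every point of the open disc. An excursion followed by its reversed arc is a loop in the closed disc whose circular part runs clockwise. Its winding number is $0$ outside the disc, and hence at most $0$ just inside the circle. So $\Gamma$ has winding number at most $1$ just inside the circle. Almost every radius is allowed, and the claim follows.

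The winding number equals $1$ on $\cU$, and at a simple point it is larger on the side $\Im w>0$. Hence $\epsilon=1=-\sigma$ at every exposed point.

\emph{Step 2: comparison of crest and trough.} Suppose that (B) fails. By Lemma \ref{lem-onesided}, $b$ is bounded and holomorphic in the upper half-plane. Its real part is non-constant. It is maximal at the highest crest $w_c$ and minimal at the lowest trough $w_t$. Hopf's lemma gives $\Im b'(w_c)>0>\Im b'(w_t)$, and so
\[
\Im B'(w_c)>\Im B'(w_t).
\]
On the other hand, \eqref{surf} gives $a\le g/q$ at $w_c$ and $a\ge g/q$ at $w_t$. By \eqref{B} and $\gamma_0\le0$,
\[
\Im B'(w_c)\le\frac{c_0\gamma_0}{\sqrt g\,q(w_c)^{3/2}}\le\frac{c_0\gamma_0}{\sqrt g\,q(w_t)^{3/2}}\le\Im B'(w_t).
\]
This is a contradiction.\qed

\subsection{Proofs of Theorem \ref{thm-gen} and Corollary \ref{cor-small}}
In case (i), Lemma \ref{lem-simple} gives (A). In case (ii), $\arg\zeta$ is strictly monotone by \eqref{B}. So $\Gamma$ is a Jordan curve and $\epsilon=-\sigma$ everywhere. If (B) failed, Lemma \ref{lem-onesided} would give $\int_0^{2\pi}B'e^{-i\sigma nw}dw=0$ for all $n\ge1$, contrary to the hypothesis. This proves Theorem \ref{thm-gen}.

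In the corollary, for small $\varepsilon$, we have $a>0$ by \eqref{surf}, $\gamma_0-2\dot\Theta>0$, and $T'>0$ by \eqref{Tprime}. Thus $\sigma=1$. Up to $o(\varepsilon)$, and with a mean surface speed $\bar q\to q_0$,
\[
\frac q{\bar q}=1-\varepsilon k_0\fg\cos w,\qquad\frac{\dot W}W=\varepsilon k_0^2q_0(\fg\sin w+i\cos w),\qquad\frac{a\bar q}g=1+\varepsilon k_0\Big(\fg-\frac1\fg\Big)\cos w .
\]
Since $B'$ has mean $i$, \eqref{B} gives
\[
-iB'=1+\varepsilon k_0\Big(\frac{3\fg}2+\frac1{2\fg}-\frac2\fv\Big)\cos w+2i\varepsilon k_0\frac\fg\fv\sin w+o(\varepsilon).
\]
The coefficient of $e^{iw}$ is
\[
\frac{\varepsilon k_0}{4\fg\fv}\big(\fv(1+3\fg^2)-4\fg(1-\fg)\big)+o(\varepsilon).
\]
By \eqref{nonexc}, case (ii) applies with $n=1$.\qed

\appendix

\section{Two properties of the steady flow}\label{app-steady}

Pressure inequalities of the following kind are known; see \cite{Var,SW}. Monotonicity of the particle drift was proved for a class of waves in \cite{Ehr}. We include short proofs of what we need.

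\begin{lemma}\label{lem-steady}
Every wave satisfies
\begin{equation}\label{Tprime}
T'(\Psi)=\oint\frac{\gamma(\Psi)-2\dot\Theta}{q^2}\,d\tau .
\end{equation}
If the wave is not flat, $\gamma\le0$ and $\gamma(m)<0$, then $T'<0$ on $[0,m]$ and $a>0$.
\end{lemma}

\begin{proof}
The period $T$ is the flux of $q^{-2}\nabla\Psi$ through one period of the streamline, so $T'=\oint\operatorname{div}(q^{-2}\nabla\Psi)\,d\tau$. The derivative of $q$ in the direction $\nabla\Psi/q$ is $\dot\Theta-\gamma$. This gives \eqref{Tprime}.

Let $\tilde P=P+gy$. Euler's equation and incompressibility give
\begin{equation}\label{CR}
\nabla\Theta=q^{-2}(-\tilde P_y,\tilde P_x).
\end{equation}
Fix a streamline with $\Psi<m$. By Bernoulli's law, $q^{-2}=Y(\tilde P)$ on it, for a smooth function $Y$ on $\R$ with $Y'>0$. Since $\Theta=0$ on the bed, Stokes' theorem on the region below the streamline gives
\[
\oint\frac{\dot\Theta}{q^2}\,d\tau=\oint Y(\tilde P)\,d\Theta=\iint Y'(\tilde P)\frac{|\nabla\tilde P|^2}{q^2}\,dx\,dy .
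\]
This is positive, since otherwise the analytic function $\tilde P$ would be constant and the wave flat. So $T'<0$ for $\Psi<m$. Also $T'(m)=\gamma(m)\oint q^{-2}d\tau<0$.

By \eqref{CR}, $\operatorname{div}(q^{-2}\nabla\tilde P)=0$. Moreover $\nabla(\tilde P+q^2/2)=-\gamma\nabla\Psi$. Therefore
\[
\operatorname{div}(q^{-2}\nabla P)+2gq^{-4}P_y=-2gq^{-4}(g+\gamma U_1)<0 .
\]
Since $P_y=-g$ on the bed, $P$ attains its minimum on $\Sigma$, where it vanishes. Hopf's lemma gives $a>0$.
\end{proof}

\section{Proof of Lemma \ref{lem-rep}}\label{app-rep}

\subsection{Integration on a lens}
Let $\mathcal L=\{|s-2R|\le4R\}\cap\{|s+2R|\le4R\}$. This lens contains $|s|\le2R$ and has two corners on the imaginary axis. For $\mathsf z\in\mathbb C\setminus\{0\}$, let $s_{\mathsf z}$ maximize $\Re(\mathsf zs)$ on $\mathcal L$. For $\mathsf z=0$ take $s_{\mathsf z}=0$. If $A$ is holomorphic and bounded on $\mathcal L$, then
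\[
(\mathcal I_{\mathsf z}A)(s)=\int_{s_{\mathsf z}}^se^{\mathsf z(s-s')}A(s')\,ds'
\]
satisfies $(\p_s-\mathsf z)\mathcal I_{\mathsf z}A=A$. Integrating along the segment,
\[
|\mathcal I_{\mathsf z}A(s)|\le\sup|A|\;|s-s_{\mathsf z}|\min\Big(1,\frac1{\Re(\mathsf z(s_{\mathsf z}-s))}\Big).
\]
As $\mathcal L$ is an intersection of discs of radius $4R$, we have $\Re(\mathsf z(s_{\mathsf z}-s))\ge|\mathsf z||s-s_{\mathsf z}|^2/(8R)$. If $\mathsf z$ is within $15^\circ$ of the imaginary axis, then $s_{\mathsf z}$ is a corner and $\Re(\mathsf z(s_{\mathsf z}-s))\ge c|\mathsf z||s-s_{\mathsf z}|$. Hence
\begin{equation}\label{lens}
\|\mathcal I_{\mathsf z}\|\le C\min\big(R,\sqrt{R/|\mathsf z|}\big),\qquad\text{and}\quad\|\mathcal I_{\mathsf z}\|\le C/|\mathsf z|\ \text{ in the latter case}.
\end{equation}

\subsection{Norms and operator bounds}
Consider functions $\mathsf F(w,s)$ on $|\Im w|\le\rho'$, $|\Re s|\le R$, $\Im\theta<\sigma\Im s\le0$, where $\rho'\le\rho/2$. Put $\tilde d(s)=\min(1,\sigma\Im s-\Im\theta)$, so that $\tilde d\le d$. For $l=0,1,2$, let $\|\mathsf F\|_{l,\rho'}$ be the infimum of all $M$ for which
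\[
\mathsf F=\int e_rA\,d\mathsf m(r)+\mathsf F_0,\qquad|A|\le M(1+r)^{-l},\qquad|\mathsf F_0|\le Me^{-c_1R/2}\,\mathsf E\,\tilde d^{\,l/2-1}.
\]
Here $A(w,r,s)$ is Borel measurable, and holomorphic in $s$ on $\mathcal L$. We do not require it to be holomorphic in $w$.

Multiplication by the coefficients of \eqref{system} or by $\Lambda^{\pm1}$ is bounded in these norms, and multiplication by $s$ has norm $O(R)$. We take $s_e=R$ in \eqref{duhamel}, put $\delta_X=X^{-5/4}$, and claim that
\begin{equation}\label{ops}
\begin{aligned}
\|\cK\mathsf F\|_{0,\rho'}&\le C\|\mathsf F\|_{2,\rho'},&\|\cJ_1\mathsf F\|_{1,\rho'}&\le C\sqrt R\,\|\mathsf F\|_{0,\rho'},\\
\|\cJ_0\mathsf F\|_{2,\rho'}&\le CR\|\mathsf F\|_{1,\rho'},\qquad&\|\p_w\mathsf F\|_{1,\rho'}&\le C\delta_X^{-1}\|\mathsf F\|_{1,\rho'+\delta_X},
\end{aligned}
\end{equation}
for $\mathsf F$ holomorphic and periodic in $w$.

For $\cK$, we have
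\[
\cK\mathsf F(w)=\int_0^\infty e^{-i(\theta-\sigma s)r'}(\mathsf F/\alpha)(w-r')\,dr',\qquad e^{-i(\theta-\sigma s)r'}e_r(w-r')=e_{r+r'}(w).
\]
The new amplitude is bounded because $(1+r)^{-2}$ is integrable. The remainder loses a factor $\tilde d^{-1}$.

For $\cJ_1$ and $\cJ_0$, put $\beta=b(w-r)-i\sigma r$, so that $e_r=e^{-i\theta r}e^{-s\beta}$. Then
\begin{align*}
\cJ_1(e_rA)&=e_rA_1-e^{(s-R)b^*(w)}(e_rA_1)|_{s=R},&A_1&=\mathcal I_{\beta+b^*(w)}A,\\
\cJ_0(e_rA)&=e_r\Lambda A_0-e_0\Lambda\,e^{-i\theta r}A_0|_{s=0},&A_0&=\mathcal I_{\beta-b(w)}(A/\Lambda).
\end{align*}
Both subscripts equal $-i\sigma r+O(1)$, and the first has real part at least $4c_1$. By \eqref{lens}, the two operators have norms at most $C\sqrt R/(1+r)$ and $CR/(1+r)$, respectively. Recall that $|e^{-i\theta r}|\le e^{-r}$. The boundary terms of $\cJ_1$ thus add up to $O(M\sqrt Re^{-2c_1R}\mathsf E)$ and go into the remainder. Those of $\cJ_0$ go into the amplitude at $r=0$.

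On remainders, integrate along the real axis and then vertically. This preserves the weight $\mathsf E$. It turns $\tilde d^{-1}$ into $1+|\log\tilde d|\le C\tilde d^{-1/2}$, and $\tilde d^{-1/2}$ into $1$.

For $\p_w$, use Cauchy's formula on the circle of radius $\delta_X$ and insert the decomposition of $\mathsf F$. On this circle $e_r$ changes by a factor $\exp(O(R\delta_X))=O(1)$, which is absorbed in the amplitude. This proves \eqref{ops}.

\subsection{Conclusion}
Let $M(\rho')=\|G\|_{1,\rho'}$. By \eqref{bound}, $M(\rho/2)\le Ce^{c_1R/2}$. By \eqref{duhamel} and \eqref{ops}, $\|F\|_{2,\rho'}\le C(1+RM(\rho'))$.

In the equation for $G$, write $\p_w\Pi=\p_w-\p_w(1-\Pi)$. By \eqref{trunc} and \eqref{bound}, the truncation error and the term containing $G(R)$ are remainders of norm $O(e^{-c_1R/2})$. Therefore
\[
M(\rho')\le\frac{C\sqrt R}{X^2}\Big(1+(R+\delta_X^{-1})M(\rho'+\delta_X)\Big)\le CX^{-3/2}+\tfrac12M(\rho'+\delta_X).
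\]
We iterate this $\lfloor\rho/(4\delta_X)\rfloor\asymp X^{5/4}$ times, which beats the initial bound. We get $M(\rho/4)\le CX^{-3/2}$, and hence
\[
\|F-e^{-sb}\Lambda F(0)\|_{2,\rho/4}=\|\cJ_0G\|_{2,\rho/4}\le CX^{-1/2}.
\]
This is the representation for $\sigma\Im s>\Im\theta$. It extends to the line $\sigma\Im s=\Im\theta$ by dominated convergence and the continuity of $F$.\qed

\end{document}
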